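\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage{indentfirst}

\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}

\newtheorem{innercustomcor}{Corollary}
\newenvironment{customcor}[1]
  {\renewcommand\theinnercustomcor{#1}\innercustomcor}
  {\endinnercustomcor}

\newtheorem{thm}{Theorem}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{obs}[thm]{Observation}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}

\begin{document}

\title{Coloring Cayley Digraphs and Artin's Conjecture for Systems of Diagonal Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
A special case of a conjecture of Artin predicts that any $R$ diagonal forms of degree $k$ over $\Q_p$ in more than $Rk^2$ variables have a nontrivial common zero. We prove this for all odd $k$, all $R$, and all primes $p$. For general odd $k$ it was previously known for $R \leq 2$. We also show that $(1+o(1))Rk\log_2 k$ variables suffice as $k \to \infty$ through odd values, uniformly in $R$, and that this is asymptotically sharp for infinitely many $k$. For even $k$ we prove the conjectured bound up to a factor $O(\log p)$, and exactly when $-1$ is a $k$th power in $\Q_p$. Our approach is to turn a system without zeros into proper colorings of the strong powers of a Cayley digraph. We bound the size of the color classes with translation invariant weights, taken first from the Quantitative Combinatorial Nullstellensatz and then from the real numbers.
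\end{abstract}

\section{Introduction}\label{intro}

Throughout, $p$ is a prime and $R$, $N$, $k$ belong to the set $\N$ of positive integers, with $k \geq 2$. We abbreviate $\{1, \ldots, n\}$ by $[n]$. The symbols $\Z_p$ and $\Q_p$ denote the $p$-adic integers and the $p$-adic numbers, $\Z/q\Z$ is the ring of integers modulo $q$, and $\F_p = \Z/p\Z$. The group of units of a ring $A$ is $A^*$.

A \emph{diagonal system} over $\Q_p$ is a tuple $F = (F_1, \ldots, F_R)$ of forms
$$F_i(z_1, \ldots, z_N) = \sum_{j=1}^N a_{i,j} z_j^k, \qquad a_{i,j} \in \Q_p.$$
We call $F$ \emph{anisotropic} if $z = 0$ is the only solution of $F(z)=0$ in $\Q_p^N$. Let $\Gamma_p(R,k)$ be the least $N$ for which no such system is anisotropic, and let $\Gamma(R,k) = \sup_p \Gamma_p(R,k)$.

Our digraphs are finite and loopless, and they may contain both of the edges $(u,v)$ and $(v,u)$. A set of vertices is \emph{independent} if it contains both ends of no edge. A coloring of the vertices is \emph{proper} if its color classes are independent. For a digraph $C$, we write $\alpha(C)$ for the maximum size of an independent set and $\chi(C)$ for the minimum number of colors in a proper coloring.

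\subsection{Artin's Conjecture and Diagonal Forms}

Artin conjectured that forms of degrees $k_1, \ldots, k_R$ over $\Q_p$ have a nontrivial common zero once the number of variables exceeds $k_1^2 + \cdots + k_R^2$. Ax and Kochen~\cite{AK65} proved this for all $p$ that are large in terms of the degrees, but Terjanian~\cite{T66} showed that it fails in general. It fails even for diagonal forms if their degrees are allowed to differ~\cite{W15}. The following case has remained open since the work of Davenport and Lewis in the 1960s.

\begin{conj}[Artin's conjecture for diagonal systems] \label{conj: artin}
For all $R$ and $k$, $\Gamma(R,k) \leq Rk^2+1$.
\end{conj}

Davenport and Lewis proved Conjecture~\ref{conj: artin} for $R=1$~\cite{DL63}, and for $R=2$ when $k$ is odd~\cite{DL69a}. Br\"udern and Godinho~\cite{BG02} proved it for $R=2$ unless $k$ has the shape $3 \cdot 2^\tau$ or $p^\tau(p-1)$. Three cubic forms are treated in~\cite{ABC91}. Atkinson, Br\"udern, and Cook~\cite{ABC92} showed that $\Gamma_p(R,k) \leq 2Rk+1$ when $p > k^{2R+2}$, a range of primes that shrinks as $R$ grows.

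The known bounds for general $R$ are further from the conjecture. Davenport and Lewis~\cite{DL69b} proved $\Gamma(R,k) \leq 9R^2k\ln(3Rk)$ for odd $k$. Low, Pitman, and Wolff~\cite{LPW88} improved this to $2R^2 k \ln k$ for large odd $k$, and they proved $\Gamma(R,k) \leq 48Rk^3 \ln(3Rk^2)$ for all $k \geq 3$. Building on~\cite{BG99}, Knapp~\cite{K01} obtained the bound $4R^2k^2$. Skinner~\cite{S21} proved bounds of order $R^2k^2$ over all finite extensions of $\Q_p$. To our knowledge, there was no degree $k \geq 3$ for which Conjecture~\ref{conj: artin} was known for all $R$, or even for which $\Gamma(R,k)$ was known to grow linearly in $R$.

\subsection{Good Covers and the Combinatorial Nullstellensatz}

The usual route to Conjecture~\ref{conj: artin} is to solve the system modulo a small power of $p$ and then apply Hensel's Lemma. Tools such as Alon's Combinatorial Nullstellensatz~\cite{A99} readily give a nontrivial solution of the congruences. However, Hensel's Lemma requires a nonsingular solution, and securing one is what costs the extra factor of $R$ or $\ln R$. Singular solutions would do no harm if we could work modulo an arbitrarily high power of $p$. The difficulty there is that carries turn the equations into polynomials of very large degree in the base $p$ digits of the variables.

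One step of our argument resembles an idea that Kaul and Mudrock~\cite{KM20} used for DP-coloring. They name the colors by elements of a finite field and call a cover \emph{good} when each of its matchings is a translation $a \mapsto a - \beta$. A translation changes only the lower order terms of a polynomial. Hence a single top coefficient handles all choices of the translations at once. In several applications they compute that coefficient with the Quantitative Combinatorial Nullstellensatz of Schauz~\cite{S08}. We need only its one variable case, which is Lagrange interpolation. Here $[X^e]_f$ denotes the coefficient of $X^e$ in $f$.

\begin{thm}[Quantitative Combinatorial Nullstellensatz in one variable] \label{thm: quant}
Let $P$ be a set of $e+1$ elements of a field $\F$. If $f \in \F[X]$ has degree at most $e$, then
$$[X^e]_f = \sum_{s \in P} f(s) \prod_{s' \in P - \{s\}} (s-s')^{-1}.$$
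\end{thm}

Since $f(X)$ and $f(X+\beta)$ have the same coefficient of $X^e$, the weights in Theorem~\ref{thm: quant} serve every translate of $P$. We apply this with $P$ the set of $k$th power residues. Instead of looking for one vector of digits from $P$ that solves the system, we look for two vectors of digits that give the system the same value, where each digit of the second lies in the translate of $P$ by the corresponding digit of the first. The equations then enter only through the number of values they take, and the carries never have to be computed.

\subsection{Outline of the Results}

Our main result is Theorem~\ref{thm: main} below, which proves Conjecture~\ref{conj: artin} in every odd degree. Our bounds are expressed through the index $\iota = \iota(p,k)$ of the subgroup of $k$th powers in $\Q_p^*$. We will see that $\iota \leq k^2$ unless $p=2$ and $k$ is a power of $2$, in which case $\iota = 2k^2$.

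In Section~\ref{color} we show that an anisotropic system properly colors the strong powers of a certain Cayley digraph with few colors. In Section~\ref{finite} we combine this with Theorem~\ref{thm: quant} to obtain a bound for even and odd degrees alike.

\begin{thm} \label{thm: all}
Suppose $(p,k) \neq (2,2)$.\footnote{Every fourth power is a square, so $\Gamma_2(R,2) \leq \Gamma_2(R,4)$. Thus the excluded case also has a bound that is linear in $R$.} Every system of $R$ diagonal forms of degree $k$ over $\Q_p$ in
$$N \geq \frac{p \ln p}{p-1} \, R \, \iota$$
variables has a nontrivial zero.
\end{thm}

Consequently $\Gamma_p(R,k) = O(Rk^2)$ for each fixed $p$. In Section~\ref{real} we keep the translation invariance but use real weights, in the manner of Lov\'asz~\cite{L79}. This removes the factor depending on $p$ whenever the digraph is symmetric.

\begin{thm} \label{thm: main}
If $-1$ is a $k$th power in $\Q_p$, then $\Gamma_p(R,k) \leq R\iota + 1 \leq Rk^2+1$ for every $R$. In particular, Conjecture~\ref{conj: artin} holds for every odd $k$ and every $R$.
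\end{thm}

In Section~\ref{apps} we give some applications. For large odd degrees, far fewer variables are needed than Artin's bound suggests.

\begin{thm} \label{thm: log}
Suppose $k$ is odd.
\begin{enumerate}
\item[(i)] $\Gamma(R,k) \leq 2Rk \log_2(2k) + 1$ for every $R$.
\item[(ii)] For each $\epsilon > 0$ there is a $k_\epsilon$ such that $\Gamma(R,k) \leq (1+\epsilon) Rk \log_2 k + 1$ for every $R$ whenever $k \geq k_\epsilon$.
\item[(iii)] If $2k+1$ is prime, then $\Gamma(R,k) > Rk \log_2 k$ for every $R$.
\end{enumerate}
\end{thm}

For $R=1$, part (ii) is a theorem of Tiet\"av\"ainen~\cite{T71}. Part (iii) comes from a classical example that goes back to Chowla and Shimura~\cite{CS63}. There are infinitely many primes congruent to $3$ modulo $4$, so (iii) shows that the constant in (ii) is optimal. For the two smallest primes we also reach almost all even degrees.

\begin{cor} \label{cor: small}
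Suppose $p \in \{2,3\}$ and $k$ is not of the form $p^\tau(p-1)$ with $\tau \geq 0$. Then $\Gamma_p(R,k) \leq Rk^2+1$ for every $R$.
\end{cor}

We do not settle Conjecture~\ref{conj: artin} for even $k$. When $-1$ is not a $k$th power in $\Q_p$, Theorem~\ref{thm: all} can miss the conjectured bound by a factor of order $\ln p$. The case $k = p-1$ is a natural one to try next.

\section{From Diagonal Systems to Colorings} \label{color}

In this section and the next we assume that $(p,k) \neq (2,2)$.

\subsection{Power Residues}

Let $p^\tau$ be the largest power of $p$ dividing $k$. Let $\gamma = \tau+2$ if $p=2$ and $k$ is even, and let $\gamma = \tau+1$ otherwise. We set
$$q = p^\gamma, \qquad d = \gcd(k,p-1), \qquad e = \frac{p-1}{d}, \qquad D = p^{\gamma-1} d,$$
and we let $H$ be the group of $k$th powers in $(\Z/q\Z)^*$. The following facts are standard.

\begin{obs} \label{obs: residues}
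With this notation, the following statements hold.
\begin{enumerate}
\item[(i)] An element of $\Z_p$ whose residue modulo $q$ lies in $H$ is the $k$th power of a unit of $\Z_p$.
\item[(ii)] $|H| = e$, and the elements of $H \cup \{0\}$ are distinct modulo $p$.
\item[(iii)] $H$ has index $D$ in $(\Z/q\Z)^*$, and $\iota = kD$. If $p=2$ and $k$ is even, then $D = 2^{\tau+1}$. Otherwise $D$ divides $k$.
\item[(iv)] $\gamma \leq k$.
\end{enumerate}
\end{obs}

\begin{proof}
For odd $p$, raising to the $k$th power maps $1+p\Z_p$ onto $1+p^{\tau+1}\Z_p$. For $p=2$ it maps $1+4\Z_2$ onto $1+2^{\tau+2}\Z_2$, and it is a bijection of $\Z_2^*$ when $k$ is odd. So every element of $1+q\Z_p$ is the $k$th power of a unit, and (i) follows.

For odd $p$, the group $(\Z/q\Z)^*$ is cyclic of order $p^\tau(p-1)$, so $|H| = e$. The kernel of reduction modulo $p$ is a $p$-group, and hence it meets $H$ trivially. For $p=2$ we have $H = \{1\}$ and $e=1$. This proves (ii).

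The index of $H$ is $p^{\gamma-1}(p-1)/e = D$. By (i) and the isomorphism $\Q_p^* \cong \Z \times \Z_p^*$, we have $\iota = kD$. If $\gamma = \tau+2$, then $D = 2^{\tau+1}$. If $\gamma = \tau+1$, then $D = p^\tau d$ is a product of two coprime divisors of $k$. This proves (iii).

Finally, $\tau + 1 \leq p^\tau \leq k$ always holds, and $\tau+2 \leq 2^\tau$ when $\tau \geq 2$. If $p=2$ and $\tau=1$, then $\gamma = 3$ and $k \geq 6$.
\end{proof}

\subsection{Coloring Strong Powers}

Let $C$ be the Cayley digraph with vertex set $\Z/q\Z$ in which $(x,y)$ is an edge when $y - x \in H$. For $n \in \N$, its \emph{strong power} $C^n$ has vertex set $(\Z/q\Z)^n$, and $(x,y)$ is an edge of $C^n$ when $x \neq y$ and $y_i - x_i \in H \cup \{0\}$ for each $i \in [n]$. For $x \in \Z/q\Z$ we write $\widetilde{x}$ for its representative in $\{0, \ldots, q-1\}$.

The next proposition rests on the fact that being a $k$th power is decided by the valuation and the first $\gamma$ digits of a $p$-adic number. Whatever happens in the later digits is irrelevant.

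\begin{pro} \label{pro: coloring}
Suppose $F$ is an anisotropic system of $R$ diagonal forms of degree $k$ in $N$ variables over $\Q_p$. Then there is a $c \in \N$ such that for every $T \in \N$,
$$\chi(C^{NT}) \leq p^{R(kT+c)}.$$
\end{pro}

\begin{proof}
After multiplying $F$ by a power of $p$, we may assume that each $a_{i,j}$ lies in $\Z_p$. The continuous function $z \mapsto \max_i |F_i(z)|_p$ is positive on the compact set $\Z_p^N \setminus (p\Z_p)^N$. So there is a $c \in \N$ such that $F(z) \not\equiv 0 \pmod{p^c}$ for every $z$ in that set. Since $F(p^tz) = p^{kt}F(z)$, it follows that
\begin{equation} \label{eq: proper}
F(z) \not\equiv 0 \pmod{p^{kT+c}} \quad \text{whenever } z \in \Z_p^N \text{ and } z \not\equiv 0 \pmod{p^T}.
\end{equation}

We write a vertex of $C^{NT}$ as an array $x = (x_{j,t})$ with $j \in [N]$ and $0 \leq t \leq T-1$. For each $j \in [N]$, define the integer
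$$Y_j(x) = \sum_{t=0}^{T-1} p^{kt} \, \widetilde{x_{j,t}}.$$
We give $x$ the color
$$\phi(x) = \left( \sum_{j=1}^N a_{i,j} Y_j(x) \bmod p^{kT+c} \right)_{i \in [R]}.$$
At most $p^{R(kT+c)}$ colors are used, so it remains to check that $\phi$ is proper.

Suppose $(x,y)$ is an edge of $C^{NT}$. For each $j \in [N]$ we find a $z_j \in \Z_p$ with $Y_j(y) - Y_j(x) = z_j^k$. If $x_{j,t} = y_{j,t}$ for all $t$, we take $z_j = 0$. Otherwise, let $t$ be the smallest index with $x_{j,t} \neq y_{j,t}$. Then $Y_j(y) - Y_j(x) = p^{kt}u$ for an integer $u$ satisfying
$$u \equiv \widetilde{y_{j,t}} - \widetilde{x_{j,t}} \pmod{p^k}.$$
Since $\gamma \leq k$, the residue of $u$ modulo $q$ is $y_{j,t} - x_{j,t}$, which lies in $H$. By Observation~\ref{obs: residues}(i), $u = v^k$ for some $v \in \Z_p^*$, and we take $z_j = p^t v$.

Because $x \neq y$, the second case occurs for some $j$. As $t \leq T-1$, we get $z = (z_1, \ldots, z_N) \not\equiv 0 \pmod{p^T}$. Now $\phi(y) - \phi(x)$ is the reduction of $F(z)$ modulo $p^{kT+c}$, and this is nonzero by~\eqref{eq: proper}.
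\end{proof}

The constant $c$ is the only trace that singular solutions of congruences leave in our argument. It disappears when $T$ tends to infinity.

\begin{cor} \label{cor: transfer}
Suppose $m > 1$ is a real number such that $\alpha(C^n) \leq (q/m)^n$ for every $n \in \N$. If there is an anisotropic system of $R$ diagonal forms of degree $k$ in $N$ variables over $\Q_p$, then
$$N \leq Rk \, \frac{\ln p}{\ln m}.$$
\end{cor}

\begin{proof}
For each $T \in \N$, Proposition~\ref{pro: coloring} gives
$$q^{NT} \leq \alpha(C^{NT}) \, \chi(C^{NT}) \leq (q/m)^{NT} p^{R(kT+c)}.$$
Hence $N \ln m \leq R(k + c/T) \ln p$. Since $c$ does not depend on $T$, we may let $T \to \infty$.
\end{proof}

\section{Using Translation Invariant Weights} \label{weights}

We now bound $\alpha(C^n)$ in two ways. Both start from a function $w$ on $\Z/q\Z$ that vanishes outside $H \cup \{0\}$. If $I$ is independent in $C^n$ and $x,y \in I$, then
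\begin{equation} \label{eq: diagonal}
\prod_{i=1}^n w(y_i - x_i) = \begin{cases} w(0)^n & \text{if } x = y, \\ 0 & \text{if } x \neq y. \end{cases}
\end{equation}

\subsection{Weights from the Nullstellensatz} \label{finite}

We first take $w$ from Theorem~\ref{thm: quant} and apply the rank argument of Haemers~\cite{H79}. The resulting bound on $\alpha(C^n)$ is not new in itself. It also follows from a theorem of Alon~\cite{A98} on the capacity of digraphs, which extends work on the cyclic triangle in~\cite{B93, CF93}.

\begin{pro} \label{pro: rank}
For every $n \in \N$, $\alpha(C^n) \leq (q-e)^n$.
\end{pro}

\begin{proof}
For $x \in \Z/q\Z$, let $\overline{x} \in \F_p$ be its reduction modulo $p$. Let $P = H \cup \{0\}$. By Observation~\ref{obs: residues}(ii), the $e+1$ elements of $P$ have distinct reductions. So we may define $w : \Z/q\Z \rightarrow \F_p$ by
$$w(s) = \prod_{s' \in P - \{s\}} (\overline{s} - \overline{s'})^{-1} \quad \text{for } s \in P,$$
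and $w(s)=0$ for $s \notin P$. Notice that $w(0) \neq 0$. Let $M$ be the $q \times q$ matrix over $\F_p$ with entries $M_{x,y} = w(y-x)$.

Suppose $f \in \F_p[X]$ has degree less than $e$. Every translate of $f$ also has degree less than $e$. So for each $x \in \Z/q\Z$, Theorem~\ref{thm: quant} gives
$$\sum_{y \in \Z/q\Z} M_{x,y} f(\overline{y}) = \sum_{s \in P} w(s) f(\overline{s} + \overline{x}) = [X^e]_{f(X + \overline{x})} = 0.$$
Thus the vector $(f(\overline{y}))_{y}$ is in the kernel of $M$. Since $e < p$, this vector is zero only when $f=0$. Hence the kernel has dimension at least $e$, and $M$ has rank at most $q-e$.

It follows that the $n$th Kronecker power of $M$ has rank at most $(q-e)^n$. By~\eqref{eq: diagonal}, its principal submatrix indexed by an independent set $I$ is a nonzero multiple of the identity. Therefore $|I| \leq (q-e)^n$.
\end{proof}

\begin{customthm}{\bf \ref{thm: all}}
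Suppose $(p,k) \neq (2,2)$. Every system of $R$ diagonal forms of degree $k$ over $\Q_p$ in $N \geq \frac{p \ln p}{p-1} R \iota$ variables has a nontrivial zero.
\end{customthm}

\begin{proof}
By Proposition~\ref{pro: rank}, Corollary~\ref{cor: transfer} applies with $m = q/(q-e)$. We have
$$\ln m = -\ln\left(1 - \frac{e}{q}\right) > \frac{e}{q} = \frac{p-1}{pD}.$$
So an anisotropic system has fewer than $\frac{p \ln p}{p-1} RkD$ variables. Since $kD = \iota$, the proof is complete.
\end{proof}

\subsection{Real Weights} \label{real}

In this subsection we assume that $-1$ is a $k$th power in $\Q_p$. Then $-1 \in H$, and so $H = -H$. Let $\omega = \exp(2\pi \sqrt{-1}/q)$, and for $a \in \Z/q\Z$ let
$$\eta(a) = \frac{1}{e} \sum_{h \in H} \omega^{ah}.$$
Each $\eta(a)$ is a real number in $[-1,1]$, and $\eta(ah) = \eta(a)$ for all $h \in H$. Moreover, $\eta(0)=1$, and $\sum_a \eta(a) = 0$ because $0 \notin H$. So $\eta$ takes a negative value. Fix a $b$ at which $\eta$ is smallest, and set
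\begin{equation} \label{eq: m}
\lambda = -\eta(b) \qquad \text{and} \qquad m = 1 + \frac{1}{\lambda}.
\end{equation}
Then $0 < \lambda \leq 1$ and $m \geq 2$.

The next proposition is an instance of Lov\'asz's eigenvalue bound on the Shannon capacity~\cite{L79}. We include the short proof.

\begin{pro} \label{pro: theta}
With $m$ as in~\eqref{eq: m}, $\alpha(C^n) \leq (q/m)^n$ for every $n \in \N$.
\end{pro}

\begin{proof}
Define $w : \Z/q\Z \rightarrow \R$ by $w(0)=1$, $w(h) = 1/(\lambda e)$ for $h \in H$, and $w(x) = 0$ otherwise. Its Fourier transform
$$\widehat{w}(a) = \sum_{x \in \Z/q\Z} w(x) \omega^{ax} = 1 + \frac{\eta(a)}{\lambda}$$
is nonnegative, and $\widehat{w}(0) = m$. Suppose $I$ is independent in $C^n$. By~\eqref{eq: diagonal} and Fourier inversion,
$$|I| = \sum_{x,y \in I} \prod_{i=1}^n w(y_i-x_i) = \frac{1}{q^n} \sum_{a \in (\Z/q\Z)^n} \left( \prod_{i=1}^n \widehat{w}(a_i) \right) \left| \sum_{x \in I} \omega^{a \cdot x} \right|^2.$$
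Every term on the right is nonnegative. Keeping only the term with $a=0$ gives $|I| \geq (m/q)^n |I|^2$, as required.
\end{proof}

To reach Artin's bound we need a lower bound on $m$ that holds for every prime. We get one by estimating the constant coefficient of a polynomial from its values. The argument is a version, for $D$ cosets, of the inequality in~\cite{L79} that relates the theta functions of a graph and its complement.

\begin{pro} \label{pro: cosets}
With $m$ as in~\eqref{eq: m}, $m^D \geq p$.
\end{pro}

\begin{proof}
Let $u_1, \ldots, u_D$ represent the cosets of $H$ in $(\Z/q\Z)^*$, and let $g \in \R[X]$ be given by
$$g(X) = \prod_{r=1}^D \frac{1}{1+\lambda} \left( \lambda + \frac{1}{e} \sum_{h \in H} X^{\widetilde{b u_r h}} \right).$$
All coefficients of $g$ are nonnegative, and $[X^0]_g \geq (\lambda/(1+\lambda))^D = m^{-D}$. The average of $g$ over the $q$th roots of unity is the sum of the coefficients $[X^j]_g$ with $q \mid j$. Hence
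\begin{equation} \label{eq: average}
\frac{1}{q} \sum_{x \in \Z/q\Z} g(\omega^x) \geq m^{-D}.
\end{equation}

On the other hand, for each $x \in \Z/q\Z$ we have
$$g(\omega^x) = \prod_{r=1}^D \frac{\lambda + \eta(b u_r x)}{1+\lambda},$$
and each factor lies in $[0,1]$. If $x$ is a unit, then $u_r x \in H$ for some $r \in [D]$. For this $r$ we have $\eta(bu_rx) = \eta(b) = -\lambda$, and so $g(\omega^x)=0$. There are exactly $q/p$ nonunits in $\Z/q\Z$. Thus the left side of~\eqref{eq: average} is at most $1/p$, which gives $m^D \geq p$.
\end{proof}

We can now prove our main result.

\begin{customthm}{\bf \ref{thm: main}}
If $-1$ is a $k$th power in $\Q_p$, then $\Gamma_p(R,k) \leq R\iota + 1 \leq Rk^2+1$ for every $R$. In particular, Conjecture~\ref{conj: artin} holds for every odd $k$ and every $R$.
\end{customthm}

\begin{proof}
Since $-1$ is not a square in $\Q_2$, at least one of $p$ and $k$ is odd. So $(p,k) \neq (2,2)$, and $D \leq k$ by Observation~\ref{obs: residues}(iii). Suppose there is an anisotropic system of $R$ diagonal forms of degree $k$ in $N$ variables over $\Q_p$. By Corollary~\ref{cor: transfer} and Propositions~\ref{pro: theta} and~\ref{pro: cosets},
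$$N \leq Rk \, \frac{\ln p}{\ln m} \leq RkD = R\iota \leq Rk^2.$$
This proves the first statement. If $k$ is odd, then $-1 = (-1)^k$ is a $k$th power in $\Q_p$ for every $p$.
\end{proof}

\section{Some Applications} \label{apps}

Our lower bounds all come from the following classical construction.

\begin{obs} \label{obs: lower}
Suppose $G$ is a diagonal form of degree $k$ in $L$ variables with integer coefficients, and $G$ has only the trivial zero modulo $p$. Then $\Gamma_p(R,k) > RkL$.
\end{obs}

\begin{proof}
For every nonzero $z \in \Q_p^L$, the value $G(z)$ is nonzero and its valuation is divisible by $k$. So the nonzero terms of $\sum_{t=0}^{k-1} p^t G(z^{(t)})$ have distinct valuations, and this form in $kL$ variables is anisotropic. Now take $R$ copies of it on disjoint sets of variables.
\end{proof}

\subsection{Forms of Odd Degree}

For part (ii) of Theorem~\ref{thm: log} we use the following estimate.

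\begin{thm}[Bourgain, Glibichuk, and Konyagin~\cite{BGK06}] \label{thm: BGK}
For every $\delta > 0$ there is a $\nu > 0$ such that the following holds for all sufficiently large primes $p$. If $H$ is a subgroup of $\F_p^*$ with $|H| \geq p^\delta$ and $a \in \F_p^*$, then
$$\left| \sum_{h \in H} \exp(2\pi\sqrt{-1}\, ah/p) \right| \leq p^{-\nu}|H|.$$
\end{thm}

\begin{customthm}{\bf \ref{thm: log}}
Suppose $k$ is odd.
\begin{enumerate}
\item[(i)] $\Gamma(R,k) \leq 2Rk \log_2(2k) + 1$ for every $R$.
\item[(ii)] For each $\epsilon > 0$ there is a $k_\epsilon$ such that $\Gamma(R,k) \leq (1+\epsilon) Rk \log_2 k + 1$ for every $R$ whenever $k \geq k_\epsilon$.
\item[(iii)] If $2k+1$ is prime, then $\Gamma(R,k) > Rk \log_2 k$ for every $R$.
\end{enumerate}
\end{customthm}

\begin{proof}
Fix a prime $p$, let $b$, $\lambda$, and $m$ be as in Section~\ref{real}, and let $\rho = \ln p / \ln m$. Corollary~\ref{cor: transfer} and Proposition~\ref{pro: theta} give $\Gamma_p(R,k) \leq Rk\rho + 1$. Notice that $\rho$ does not depend on $R$, and that $\rho \leq \log_2 p$ because $m \geq 2$.

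For (i), we may therefore assume $p > k$, so that $q=p$. Parseval's identity gives $\sum_a \eta(a)^2 = p/e$. Since $\eta(0)=1$ and $\eta$ equals $-\lambda$ on the $e$ elements of $bH$, we have $e\lambda^2 \leq p/e - 1$. Hence
$$\lambda^2 \leq \frac{p-1}{e^2} = \frac{d^2}{p-1} \leq \frac{k^2}{p-1}.$$
It follows that $p \leq k^2(m-1)^2 + 1 \leq k^2m^2$. Thus $\rho \leq 2 + 2\ln k/\ln m \leq 2\log_2(2k)$.

For (ii), we have $\rho \leq (1+\epsilon)\log_2 k$ whenever $p \leq k^{1+\epsilon}$. So suppose $p > k^{1+\epsilon}$, and let $\delta = \epsilon/(2+2\epsilon)$. Then $q=p$, and when $k$ is large in terms of $\epsilon$,
$$|H| \geq \frac{p-1}{k} \geq \frac{1}{2} p^{2\delta} \geq p^\delta.$$
For large $k$, Theorem~\ref{thm: BGK} now gives $\lambda \leq p^{-\nu}$, where $\nu > 0$ depends only on $\epsilon$. Hence $m > p^\nu$ and $\rho < 1/\nu$. This is at most $\log_2 k$ once $k \geq 2^{1/\nu}$.

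For (iii), let $p = 2k+1$ and $L = \lfloor \log_2 p \rfloor$, so that $L > \log_2 k$. The $k$th powers modulo $p$ are $0$, $1$, and $-1$. A nontrivial combination of $1, 2, \ldots, 2^{L-1}$ with coefficients in $\{0,1,-1\}$ has absolute value between $1$ and $2^L-1$, and $2^L - 1 < p$. So Observation~\ref{obs: lower} applies to $G = \sum_{i=1}^{L} 2^{i-1} z_i^k$.
\end{proof}

For a particular $p$ and $k$ one can compute $m$ exactly. For example, when $p=7$ and $k=3$ we have $H = \{1,-1\}$ and $\lambda = \cos(\pi/7)$. Then $3 \ln 7/\ln m < 7.82$, so an anisotropic system of $R$ diagonal cubic forms over $\Q_7$ has fewer than $7.82R$ variables. For $R=2$ this gives $\Gamma_7(2,3) \leq 16$, which is the exact value found by Davenport and Lewis~\cite{DL66}.

\subsection{Forms of Even Degree}

Theorem~\ref{thm: all} is sharp up to its factor $p \ln p/(p-1)$. Indeed, if $p$ is odd and $k = p-1$, then Observation~\ref{obs: lower} applies to $z_1^k + \cdots + z_k^k$ and gives $\Gamma_p(R,k) > Rk^2 = R\iota$. The bound in Theorem~\ref{thm: main} can be attained exactly.

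\begin{pro} \label{pro: quadratic}
If $p \equiv 1 \pmod 4$, then $\Gamma_p(R,2) = 4R+1$ for every $R$.
\end{pro}

\begin{proof}
Since $-1$ is a square in $\Q_p$, the upper bound follows from Theorem~\ref{thm: main}. For the lower bound, apply Observation~\ref{obs: lower} to $z_1^2 - uz_2^2$, where $u$ is a quadratic nonresidue modulo $p$.
\end{proof}

Finally, Theorem~\ref{thm: all} gives Artin's bound whenever $k/D \geq p \ln p/(p-1)$. When $p$ is $2$ or $3$, this and Theorem~\ref{thm: main} leave only one sequence of degrees.

\begin{customcor}{\bf \ref{cor: small}}
Suppose $p \in \{2,3\}$ and $k$ is not of the form $p^\tau(p-1)$ with $\tau \geq 0$. Then $\Gamma_p(R,k) \leq Rk^2+1$ for every $R$.
\end{customcor}

\begin{proof}
By Theorem~\ref{thm: main}, we may assume that $k$ is even. If $p=2$, then $k \geq 3 \cdot 2^\tau$ and $D = 2^{\tau+1}$, so $k/D \geq 3/2 > 2\ln 2$. If $p=3$, then $D = 2 \cdot 3^\tau$ is a proper divisor of $k$, so $k/D \geq 2 > \frac{3}{2}\ln 3$. In both cases $Rk^2 \geq \frac{p \ln p}{p-1} R\iota$, and Theorem~\ref{thm: all} applies.
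\end{proof}

\begin{thebibliography}{99}

\bibitem{A98} N. Alon, On the capacity of digraphs, \emph{European J. Combin.} 19 (1998), 1--5.

\bibitem{A99} N. Alon, Combinatorial Nullstellensatz, \emph{Combin. Probab. Comput.} 8 (1999), 7--29.

\bibitem{ABC91} O. D. Atkinson, J. Br\"udern, and R. J. Cook, Three additive cubic equations, \emph{Acta Arith.} 60 (1991), 29--83.

\bibitem{ABC92} O. D. Atkinson, J. Br\"udern, and R. J. Cook, Simultaneous additive congruences to a large prime modulus, \emph{Mathematika} 39 (1992), 1--9.

\bibitem{AK65} J. Ax and S. Kochen, Diophantine problems over local fields I, \emph{Amer. J. Math.} 87 (1965), 605--630.

\bibitem{B93} A. Blokhuis, On the Sperner capacity of the cyclic triangle, \emph{J. Algebraic Combin.} 2 (1993), 123--124.

\bibitem{BGK06} J. Bourgain, A. A. Glibichuk, and S. V. Konyagin, Estimates for the number of sums and products and for exponential sums in fields of prime order, \emph{J. London Math. Soc.} 73 (2006), 380--398.

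\bibitem{BG99} J. Br\"udern and H. Godinho, On Artin's conjecture, I: Systems of diagonal forms, \emph{Bull. London Math. Soc.} 31 (1999), 305--313.

\bibitem{BG02} J. Br\"udern and H. Godinho, On Artin's conjecture, II: Pairs of additive forms, \emph{Proc. London Math. Soc.} 84 (2002), 513--538.

\bibitem{CF93} A. R. Calderbank, P. Frankl, R. L. Graham, W.-C. W. Li, and L. A. Shepp, The Sperner capacity of linear and nonlinear codes for the cyclic triangle, \emph{J. Algebraic Combin.} 2 (1993), 31--48.

\bibitem{CS63} S. Chowla and G. Shimura, On the representation of zero by a linear combination of $k$-th powers, \emph{Norske Vid. Selsk. Forh. (Trondheim)} 36 (1963), 169--176.

\bibitem{DL63} H. Davenport and D. J. Lewis, Homogeneous additive equations, \emph{Proc. Roy. Soc. London Ser. A} 274 (1963), 443--460.

\bibitem{DL66} H. Davenport and D. J. Lewis, Cubic equations of additive type, \emph{Philos. Trans. Roy. Soc. London Ser. A} 261 (1966), 97--136.

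\bibitem{DL69a} H. Davenport and D. J. Lewis, Two additive equations, in \emph{Number Theory}, Proc. Sympos. Pure Math. 12, Amer. Math. Soc., 1969, 74--98.

\bibitem{DL69b} H. Davenport and D. J. Lewis, Simultaneous equations of additive type, \emph{Philos. Trans. Roy. Soc. London Ser. A} 264 (1969), 557--595.

\bibitem{H79} W. Haemers, On some problems of Lov\'asz concerning the Shannon capacity of a graph, \emph{IEEE Trans. Inform. Theory} 25 (1979), 231--232.

\bibitem{KM20} H. Kaul and J. A. Mudrock, Combinatorial Nullstellensatz and DP-coloring of graphs, \emph{Discrete Math.} 343 (2020), 112115.

\bibitem{K01} M. P. Knapp, Systems of diagonal equations over $p$-adic fields, \emph{J. London Math. Soc.} 63 (2001), 257--267.

\bibitem{L79} L. Lov\'asz, On the Shannon capacity of a graph, \emph{IEEE Trans. Inform. Theory} 25 (1979), 1--7.

\bibitem{LPW88} L. Low, J. Pitman, and A. Wolff, Simultaneous diagonal congruences, \emph{J. Number Theory} 29 (1988), 31--59.

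\bibitem{S08} U. Schauz, Algebraically solvable problems: describing polynomials as equivalent to explicit solutions, \emph{Electron. J. Combin.} 15 (2008), R10.

\bibitem{S21} C. Skinner, Solving diagonal diophantine equations over general $p$-adic fields, \emph{Illinois J. Math.} 65 (2021).

\bibitem{T66} G. Terjanian, Un contre-exemple \`a une conjecture d'Artin, \emph{C. R. Acad. Sci. Paris S\'er. A-B} 262 (1966), A612.

\bibitem{T71} A. Tiet\"av\"ainen, On a problem of Chowla and Shimura, \emph{J. Number Theory} 3 (1971), 247--252.

\bibitem{W15} T. D. Wooley, Artin's conjecture and systems of diagonal equations, \emph{Forum Math.} 27 (2015), 2259--2265.

\end{thebibliography}

\end{document}
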